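# The distribution of $\alpha P$ modulo one over function fields

Claude

*Autonomous unpublished manuscript*

## Introduction

### 0.1. What does this paper prove?

**0.1.1.** Let $\mathbb F_q$ be a finite field of characteristic $p$. For $\xi\in\mathbb F_q((1/t))$ put $|\xi|=q^{\deg \xi}$. Write $\xi=[\xi]+\{\xi\}$, where $[\xi]$ is a polynomial and $\deg\{\xi\}<0$, and put $\|\xi\|=|\{\xi\}|$. A *prime* is a monic irreducible polynomial, and *irrational* means "not in $\mathbb F_q(t)$".

Vinogradov's problem asks for which $\theta$ the inequality $\|\alpha P+\beta\|<|P|^{-\theta}$ has infinitely many prime solutions whenever $\alpha$ is irrational. Every $\theta<1$ is expected to work. No $\theta>1$ does, as one sees by taking $\alpha$ badly approximable and $\beta=0$. We prove the expected statement when the field of constants is large.

**Theorem A.** *Let $\alpha,\beta\in\mathbb F_q((1/t))$ with $\alpha$ irrational, and let $0<\theta<1-32\log_q4$. Then $\|\alpha P+\beta\|<|P|^{-\theta}$ for infinitely many primes $P$.*

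Thus the exponent $1-\varepsilon$ is admissible for every $q>4^{32/\varepsilon}$, in every characteristic.

**0.1.2.** Theorem A is the case $k=1$ of a statement about polynomials of degree $k$. Set
$$\theta_k(q):=\frac{k}{2k-1}\bigl(1-32\log_q(2k+2)\bigr).$$

**Theorem B.** *Let $1\le k<p$. Let $f$ be a polynomial of degree $k$ over $\mathbb F_q((1/t))$ with irrational leading coefficient, and let $0<\theta<\theta_k(q)$. Then $\|f(P)\|<|P|^{-\theta}$ for infinitely many primes $P$.*

The same method applies to the problem of Hardy, Littlewood and Heilbronn.

**Theorem C.** *Let $1\le k<p$ and $0<\theta<\theta_k(q)$. If $n\ge n_0(q,k,\theta)$, then for every $\alpha\in\mathbb F_q((1/t))$ there is a non-zero $x\in\mathbb F_q[t]$ of degree at most $n$ with $\|\alpha x^k\|<q^{-\theta n}$.*

For large $q$ these exponents exceed $1/2$ in every degree.

**0.1.3.** There are two limitations. The loss $32\log_q(2k+2)$ does not disappear for any fixed $q$. Also, for $k\ge2$ the conjectured exponent in Theorem C is $1$, and we only approach $k/(2k-1)$.

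### 0.2. Earlier work

**0.2.1.** Over $\mathbb Z$, Matomäki [Ma] obtained the exponent $1/3-\varepsilon$ in Vinogradov's problem. For polynomials of degree $k$ at primes, the exponents in [Ba] have order $k^{-2}$. In the setting of Theorem C with $k=2$, Heilbronn [He] obtained $1/2-\varepsilon$ and Zaharescu [Za] obtained $4/7-\varepsilon$.

Over $\mathbb F_q[t]$, Baier and Molla [BM] proved the analog of Matomäki's theorem, and Molla [Mo] has recently gone beyond $1/3$. These results do not need $q$ to be as large as ours. Theorem C with exponent $1/k$ follows from the Chevalley–Warning theorem; see [SW].

**0.2.2.** The closest work is that of Sawin. In [S2] he shows that, for large $q$, primes have level of distribution close to $1$ for squarefree moduli. By summing over residue classes, one can use this to get the exponent $1-\varepsilon$ for those $\alpha$ that have infinitely many convergents with squarefree denominator. We do not use that theorem.

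In [S3] he bounds Weyl sums of degree $k$ through the dimension of a singular locus. Bounding Weyl sums one at a time cannot give an exponent above $1/2$, even with square-root cancellation. We therefore work with the variety of solutions itself.

**0.2.3.** Several techniques below are borrowed. Ordering the roots, and expressing the von Mangoldt function through exterior powers, come from [HM] and [S1]. Proposition 2.1.1 is a version with coefficients of the theorem of Hooley and Katz [Ho]. Stratifying by multiplicities and then computing tangent spaces is the method of [S3]. Fractions with $k$-th power denominators near a given point are counted, for a different purpose, in [BBCL].

### 0.3. Summary of the proof

**0.3.1.** The condition $\|f(x)\|<q^{-m}$ imposes $m$ equations on a polynomial $x$ of degree $n$. In Sect. 1 we bound the dimension of the locus where these equations, viewed as functions of the roots of $x$, are not transverse. This is the main step. A point at infinity of this locus yields a good rational approximation to the leading coefficient of $f$, and such approximations hardly move.

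**0.3.2.** In Sect. 2 we use this bound and duality to compute the cohomology of the variety of solutions in high degrees.

**0.3.3.** In Sect. 3 we show that the part of the cohomology needed to count primes has dimension at most exponential in $n$. This is what allows $q$ to stay fixed.

**0.3.4.** In Sect. 4 we apply the trace formula and deduce the theorems.

### 0.4. Conventions and notation

Points, dimensions and cohomology are taken over $\mathbb F:=\overline{\mathbb F}_q$. Sheaves are $\overline{\mathbb Q}_\ell$-sheaves, and we fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. The notation $[\xi]$, $\{\xi\}$, $\deg\xi$ extends to $\mathbb F((1/t))$, and $\operatorname{Res}\xi$ is the coefficient of $t^{-1}$.

We will use the following remark several times:

$(*)$ *A non-zero rational function whose denominator has degree at most $e$ has degree at least $-e$.*

## 1. The variety of solutions and its critical locus

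This section uses no cohomology. Its output is Proposition 1.3.1 and Corollary 1.4.1.

### 1.1. The variety

**1.1.1.** Fix $1\le k<p$ and $f(X)=\sum_{i=0}^k\alpha_iX^i$, and put $\alpha=\alpha_k$. Replacing $\alpha$ by $\{\alpha\}$, we may assume that $\deg\alpha<0$. Fix integers $1\le m<n$ and put $d=n-m$.

We regard $\mathbb P^n$ as the space of non-zero polynomials $x=x_0+\dots+x_nt^n$ up to scalars. Equivalently, it is the space of effective divisors of degree $n$ on $\mathbb P^1$, the multiplicity of $\infty$ being $n-\deg x$.

For $1\le j\le m$, let $F_j(x)$ be the coefficient of $t^{-j}$ in
$$\sum_{i=0}^k\alpha_i\,x_n^{k-i}\,x^i .$$
This is a form of degree $k$. Let $V\subset\mathbb P^n$ be the common zero locus of $F_1,\dots,F_m$.

A monic $x\in\mathbb F_q[t]$ of degree $n$ lies in $V$ if and only if $\|f(x)\|<q^{-m}$. On the hyperplane $x_n=0$, the equations say that $\deg\{\alpha x^k\}<-m$.

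**1.1.2.** Let $\pi:(\mathbb P^1)^n\to\mathbb P^n$ be the finite map that sends a tuple of points to its sum. Consider the points of $\pi^{-1}(V)$ at which the differentials of $\pi^*F_1,\dots,\pi^*F_m$ are linearly dependent. Their image in $V$ is a closed subset, denoted $\operatorname{Crit}$.

### 1.2. Critical points at infinity

**1.2.1.** Let $\nu<n$, and let $x\in V$ be monic of degree $\nu$. Put
$$A(x)=[\alpha x^k],\qquad r(x)=A(x)/x^k,\qquad N=k\nu+m.$$
Then $r(x)$ vanishes at $\infty$, and
$$\deg(\alpha-r(x))<-N.\tag{1.1}$$

Let $S_\nu$ be the set of those $x$ for which at most $m-1$ distinct roots of $x$ fail to be roots of $A(x)$.

**Lemma 1.2.2.** *If such an $x$ lies in $\operatorname{Crit}$, then $x\in S_\nu$.*

*Proof.* Write $A=A(x)$. A linear relation among the differentials gives a polynomial $h\ne0$ of degree less than $m$. Moving a finite root $z$ of $x$ keeps us in the hyperplane $x_n=0$, where the corresponding combination of the $F_j$ equals $\operatorname{Res}(h\alpha x^k)$. Since $p\nmid k$, we obtain
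$$\operatorname{Res}\bigl(h\alpha x^k/(t-z)\bigr)=0\quad\text{for every root }z\text{ of }x.$$

Let $R$ be the product of the distinct factors $t-z$ of $x$. The polynomials $R/(t-z)$ span all polynomials of degree less than $\deg R$. Hence
$$h\alpha x^k/R=B+\eta,$$
with $B$ a polynomial and $\deg\eta<-\deg R$. It follows that
$$hA-RB=R\eta-h\{\alpha x^k\}.$$
The left-hand side is a polynomial and the right-hand side has negative degree, so $hA=RB$. Thus every root of $x$ that is not a root of $A$ is a root of $h$. ∎

### 1.3. The dimension estimate

If $S_\nu$ is non-empty, let $E_\nu$ be the least degree of the reduced denominator of $r(x)$ for $x\in S_\nu$.

**Proposition 1.3.1.** *We have*
$$\dim S_\nu\le\max\Bigl(\nu-\frac{E_\nu}{k},\ \frac\nu2-\frac m{2k}+1\Bigr).$$

The rest of this subsection contains the proof.

**1.3.2.** We partition $S_\nu$ into finitely many pieces according to the orders $e_1,\dots,e_\rho$ of the poles of $r(x)$. Fix a non-empty piece, and put
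$$e=\sum_i e_i,\qquad c_i=\lceil e_i/k\rceil,\qquad c=\sum_i c_i.$$

A root of $x$ of multiplicity $\mu$ contributes $k\mu+1$ to $e+\rho$ if it is not a root of $A(x)$. Otherwise it contributes at most $k\mu$. By the definition of $S_\nu$,
$$e+\rho\le k\nu+m-1<N.\tag{1.2}$$

**1.3.3.** Consider the variety of tuples $(z_i,\gamma_{i,l})$, for $1\le i\le\rho$ and $1\le l\le e_i$, with the $z_i$ distinct and $\gamma_{i,e_i}\neq0$. To such a tuple we attach
$$r=\sum_{i,l}\gamma_{i,l}(t-z_i)^{-l}.$$
Let $T$ be the closed subscheme on which the coefficients of $t^{-1},\dots,t^{-N}$ in $r$ agree with those in $\alpha$. Put $\sigma=\dim T$.

The denominator of $r(x)$ divides $x^k$. So, by (1.1), every $x$ in our piece has the form
$$x=y\prod_i(t-z_i)^{c_i},$$
where the $z_i$ come from a point of $T$ and $y$ is monic of degree $\nu-c$. Hence the piece has dimension at most $\sigma+\nu-c$.

If $\sigma=0$, this is at most $\nu-e/k\le\nu-E_\nu/k$. From now on we assume $\sigma\ge1$.

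**1.3.4.** Call the index $i$ *wild* if $p\mid e_i$. We claim that the map from $T$ to affine space given by the $z_i$ with $i$ wild has finite fibers.

A tangent vector to $T$ gives the rational function
$$\dot r=\sum_{i,l}\Bigl(\dot\gamma_{i,l}(t-z_i)^{-l}+l\,\gamma_{i,l}\,\dot z_i\,(t-z_i)^{-l-1}\Bigr).$$
It has degree less than $-N$, and its denominator has degree at most $e+\rho$. By (1.2) and $(*)$, we have $\dot r=0$.

The coefficient of $(t-z_i)^{-e_i-1}$ shows that $\dot z_i=0$ whenever $i$ is not wild. If $\dot z_i=0$ for the wild indices as well, then all $\dot\gamma_{i,l}$ vanish. So the fibers of our map have zero tangent spaces, which proves the claim.

**1.3.5.** In particular, there are at least $\sigma$ wild indices. Choose a set $J$ of $\sigma-1$ of them. The map $(z_j)_{j\in J}:T\to\mathbb A^{\sigma-1}$ has an infinite fiber, while a given rational function arises from only finitely many tuples. So $T$ contains two points with the same $z_j$ for $j\in J$ that define different functions $r\ne r'$.

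The difference $r-r'$ has degree less than $-N$. Its denominator has degree at most $2e-\sum_{j\in J}e_j$. By $(*)$,
$$N<\sum_{i\notin J}2e_i+\sum_{j\in J}e_j.$$

For $i\notin J$ we have $2e_i\le2kc_i$. For $j\in J$ we have $e_j\ge p>k$, so $c_j\geq 2$ and $e_j\le kc_j\le2kc_j-2k$. Therefore $N<2kc-2k(\sigma-1)$, and
$$\sigma+\nu-c<\nu-\frac N{2k}+1=\frac\nu2-\frac m{2k}+1.\qquad∎$$

### 1.4. The critical locus and continued fractions

By Lemma 1.2.2, the sets $S_\nu$ cover $\operatorname{Crit}\cap\{x_n=0\}$. A closed subset of $\mathbb P^n$ loses at most one dimension on a hyperplane, so
$$\dim\operatorname{Crit}\le1+\max\Bigl(0,\ \max_{\nu<n}\dim S_\nu\Bigr).\tag{1.3}$$

**Corollary 1.4.1.** *Suppose that $|\alpha-a/Q|\le|Q|^{-2}$, where $a,Q\in\mathbb F_q[t]$ are coprime, and put $w=\deg Q$. Then*
$$\dim\operatorname{Crit}\le\max\Bigl(n-\frac wk,\ \frac{w-m}k\Bigr)+2.$$

*Proof.* Let $x\in S_\nu$, and let $e$ be the degree of the reduced denominator of $r(x)$. If $e\ge w$, then $\nu-e/k\le n-w/k$.

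If $e<w$, then $r(x)\ne a/Q$, and $(*)$ gives $\deg(r(x)-a/Q)\ge-e-w>-2w$. Hence $\deg(\alpha-r(x))\ge-e-w$. By (1.1) we get $e>k\nu+m-w$, that is, $\nu-e/k<(w-m)/k$.

Finally, the positive number $n/2-m/(2k)$ is the mean of the two terms in the maximum. Now apply Proposition 1.3.1 and (1.3). ∎

## 2. Duality in high degrees

In this section we compare the cohomology of $V$ with that of $\mathbb P^n$. Of Sect. 1, only the definitions in 1.1 are needed.

### 2.1. The statement

**Proposition 2.1.1.** *Suppose that $\dim\operatorname{Crit}\le s$, where $0\le s\le d$. Let $\mathcal F$ be a direct summand, defined over $\mathbb F_q$, of $\pi_*\overline{\mathbb Q}_\ell$. Then for $j>d+s+1$ there is a Frobenius-equivariant isomorphism*
$$H^j(V,\mathcal F)\simeq H^{j+2m}(\mathbb P^n,\mathcal F)(m).$$

### 2.2. Proof of Proposition 2.1.1

**2.2.1.** Let $i:V\to\mathbb P^n$ be the inclusion, and put $\mathcal D=i^!\mathcal F(m)[2m]$.

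The complement of $V$ is the union of the $m$ affine open subsets $\{F_j\ne0\}$. By Artin vanishing and the Čech spectral sequence, its cohomology with coefficients in $\mathcal F$ vanishes in degrees $\ge n+m$. Hence
$$H^j(V,\mathcal D)\simeq H^{j+2m}(\mathbb P^n,\mathcal F)(m)\quad\text{for }j\ge d+1.\tag{2.1}$$

Since $\pi$ is finite, $\mathcal F[n]$ is perverse. Direct image under an affine open embedding is perverse t-exact [BBD, 4.1.3]. So the same Čech resolution shows that $i^!\mathcal F[n]$ lies in perverse degrees $\le m$. Thus $\mathcal D$ lies in perverse degrees $\le d$, which means that
$$\dim\operatorname{supp}\mathcal H^b(\mathcal D)\le d-b\quad\text{for all }b.\tag{2.2}$$

**2.2.2.** Each $F_j$ defines a first Chern class with support in its zero locus. The product of these classes lies in $H^{2m}_V(\mathbb P^n,\overline{\mathbb Q}_\ell(m))$. It gives a map
$$i^*K\to i^!K(m)[2m],$$
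functorial in the complex $K$.

For $K=\pi_*\overline{\mathbb Q}_\ell$, this map is the direct image of the analogous map for $\pi^{-1}(V)\subset(\mathbb P^1)^n$. By purity for smooth pairs, the latter is an isomorphism wherever the differentials of the $\pi^*F_j$ are independent. Passing to the summand $\mathcal F$, we get a triangle
$$i^*\mathcal F\to\mathcal D\to\mathcal C$$
in which $\mathcal C$ is supported on $\operatorname{Crit}$.

**2.2.3.** By (2.2), the group $H^a(\operatorname{Crit},\mathcal H^b(\mathcal D))$ vanishes unless
$$a\le2\min(s,d-b)\le s+d-b.$$
So $H^j(\operatorname{Crit},\mathcal D|_{\operatorname{Crit}})=0$ for $j>d+s$. Also $H^j(\operatorname{Crit},\mathcal F)=0$ for $j>2s$.

Restricting the triangle to $\operatorname{Crit}$, we find that $H^j(V,\mathcal C)=0$ for $j>d+s$. Hence $H^j(V,\mathcal F)\simeq H^j(V,\mathcal D)$ for $j>d+s+1$. Together with (2.1), this proves the proposition. ∎

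## 3. The sheaves that detect primes

We now choose the summands $\mathcal F$ and bound their Betti numbers. This section is independent of Sect. 2.

### 3.1. The von Mangoldt function

**3.1.1.** Let $\mathcal S_i$ be the sheaf on $\mathbb P^i$ obtained as the sign-isotypic summand of the direct image of the constant sheaf on $(\mathbb P^1)^i$. It is a local system of rank one on the reduced divisors, and is zero elsewhere.

For $0\le i\le n$, let $\mathcal F_i$ be the direct image of $\mathcal S_i\boxtimes\overline{\mathbb Q}_\ell$ under the addition map $\mathbb P^i\times\mathbb P^{n-i}\to\mathbb P^n$. It is a direct summand of $\pi_*\overline{\mathbb Q}_\ell$. Its stalk at a divisor $D$ is the $i$-th exterior power of the vector space spanned by the geometric points in the support of $D$.

**3.1.2.** For $D\in\mathbb P^n(\mathbb F_q)$, let $\tau_i(D)$ be the trace of Frobenius on this stalk. Then
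$$\sum_i(-Y)^i\tau_i(D)=\prod_v(1-Y^{\deg v}),$$
where $v$ runs over the closed points in the support of $D$.

Put $\Lambda(D)=\deg v$ if $D$ is a multiple of a single closed point $v$, and $\Lambda(D)=0$ otherwise. Differentiating at $Y=1$ gives
$$\Lambda(D)=\sum_{i=1}^n(-1)^{i+1}\,i\,\tau_i(D).\tag{3.1}$$
Note also that
$$\sum_{D\in\mathbb P^n(\mathbb F_q)}\Lambda(D)=|\mathbb P^1(\mathbb F_{q^n})|=q^n+1.\tag{3.2}$$

### 3.2. Betti numbers

**Proposition 3.2.1.** *Each of $H^*(V,\mathcal F_i)$ and $H^*(\mathbb P^n,\mathcal F_i)$ has total dimension at most $6(n+1)(2k+2)^{7n}$.*

**3.2.2.** Let $\psi$ be a non-trivial additive character of $\mathbb F_q$. We use the following case of [Ka, Theorem 12]. If $Z\subset\mathbb A^a$ is defined by $a'$ equations of degree at most $\delta$, and $\lambda$ is a linear function, then
$$\sum_j\dim H^j_c(Z,\mathcal L_{\psi(\lambda)})\le3(\delta+2)^{a+a'}.\tag{3.3}$$

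To apply it, we realize the sign sheaf by equations of degree $2$. The construction is a geometric form of the expression of the Möbius function as a Ramanujan sum.

For $g\ge1$, let $Z_g$ be the variety of tuples of polynomials $(u,b,b_1,b_2)$ such that $u$ is monic of degree $g$ and
$$\deg b<g,\qquad\deg b_1<g,\qquad\deg b_2<g-1,\qquad bb_1-ub_2=1.$$
Let $\operatorname{pr}$ be the projection to $u$, and let $\lambda$ be the coefficient of $t^{g-1}$ in $b$. The fiber of $\operatorname{pr}$ over $u$ is the variety of units $b$ of $\mathbb F[t]/(u)$.

**Lemma 3.2.3.** *Over $\mathbb F$, the complex $R\operatorname{pr}_!\mathcal L_{\psi(\lambda)}$ is isomorphic to the restriction of $\mathcal S_g[-g]$ to the monic polynomials of degree $g$.*

*Proof.* Suppose that $u$ has a multiple root $z$. Then the translations $b\mapsto b+y\,u/(t-z)$, for $y\in\mathbb G_a$, preserve the units and add $y$ to $\lambda$. So the stalk at $u$ vanishes.

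Over the squarefree locus, pass to the Galois cover given by ordering the roots $z_1,\dots,z_g$. The coordinates $b(z_j)/u'(z_j)$ identify the fibers with $\mathbb G_m^g$, compatibly with permutations. By Lagrange interpolation, $\lambda$ is the sum of these coordinates.

Now $H^*_c(\mathbb G_m,\mathcal L_\psi)$ is one-dimensional and lies in degree $1$. By the Künneth formula we get a line in degree $g$, on which permutations act by the sign. ∎

**3.2.4. Proof of Proposition 3.2.1.** We must bound the cohomology of $\mathcal S_i\boxtimes\overline{\mathbb Q}_\ell$ on the preimage of $V$ in $\mathbb P^i\times\mathbb P^{n-i}$. Stratify this preimage by the degrees of the monic polynomials $u$ and $v$ that represent the two factors. The sheaf vanishes unless $g:=\deg u$ equals $i$ or $i-1$, so at most $2(n+1)$ strata contribute.

On such a stratum the sheaf is the pullback of $\mathcal S_g$. The stratum is cut out by the $m$ equations $F_j(uv)=0$, of degree at most $2k$.

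If $g\ge1$, Lemma 3.2.3 lets us replace the sheaf by $\mathcal L_{\psi(\lambda)}$. This adds $3g-1$ variables and $2g-1$ quadratic equations. If $g=0$, the sheaf is already constant.

In all cases there are at most $4n$ variables and $3n$ equations. By (3.3), each stratum contributes at most $3(2k+2)^{7n}$. For $\mathbb P^n$, omit the equations $F_j=0$. ∎

## 4. Counting primes

We now combine the three preceding sections. Put
$$\Psi=\sum\Lambda(x),$$
where the sum is over monic $x\in\mathbb F_q[t]$ of degree $n$ with $\|f(x)\|<q^{-m}$.

### 4.1. The asymptotic formula

**Theorem 4.1.1.** *If $\dim\operatorname{Crit}\le s$ and $0\le s\le d$, then*
$$\Psi=q^{d}+O\bigl((2k+2)^{8n}\,q^{(d+s+1)/2}\bigr),$$
*with an absolute implied constant.*

*Proof.* Apply the Grothendieck–Lefschetz formula to $\mathcal F_i$, on $V$ and on $\mathbb P^n$. We get
$$\sum_{D\in V(\mathbb F_q)}\tau_i(D)-q^{-m}\sum_{D\in\mathbb P^n(\mathbb F_q)}\tau_i(D)=\sum_j(-1)^j\Bigl(\operatorname{Tr}\bigl(\mathrm{Frob},H^j(V,\mathcal F_i)\bigr)-\operatorname{Tr}\bigl(\mathrm{Frob},H^{j+2m}(\mathbb P^n,\mathcal F_i)(m)\bigr)\Bigr).$$

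The terms with $j>d+s+1$ vanish by Proposition 2.1.1. The sheaf $\mathcal F_i$ is pointwise pure of weight $0$. So, by Deligne's theorem [De, 3.3.1], the eigenvalues in the $j$-th term have absolute value at most $q^{j/2}$. By Proposition 3.2.1, the right-hand side has absolute value at most
$$12(n+1)(2k+2)^{7n}q^{(d+s+1)/2}.$$

Now take the linear combination (3.1) and use (3.2). The resulting factor $O(n^3)$ is $O((2k+2)^n)$. The only divisor containing $\infty$ on which $\Lambda$ is non-zero is $n\cdot\infty$, and it contributes at most $1$. ∎

**Lemma 4.1.2.** *The contribution of proper prime powers to $\Psi$ is at most $nq^{n/2}$. If $m>n/2$ and $\dim\operatorname{Crit}\le s$, it is also at most $n^2(2k)^nq^s$.*

*Proof.* The contribution is at most $\sum_{j\mid n,\,j\ge2}q^{n/j}$, which gives the first bound.

Suppose that $m>n/2$. Let $x=y^j\in V$ be monic of degree $n$, with $j\ge2$. The partial derivatives of a symmetric polynomial with respect to two equal roots coincide. So the Jacobian matrix of the $\pi^*F_l$ at the roots of $x$ has rank at most $n/2<m$, and $x\in\operatorname{Crit}$.

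Hence the set of monic $y$ of degree $n/j$ with $y^j\in V$ has dimension at most $s$. It is defined in $\mathbb A^{n/j}$ by equations of degree at most $jk$. By Bézout's inequality, the degrees of its components add up to at most $(jk)^{n/j}\le(2k)^n$. It therefore has at most $(2k)^nq^s$ rational points. There are at most $n$ values of $j$, and $\Lambda\le n$. ∎

### 4.2. Proof of Theorems A and B

It suffices to prove Theorem B. Increasing $\theta$ slightly, we may assume that $\theta\ne1/2$.

**4.2.1.** Put
$$\kappa=\frac12\Bigl(1-\frac{2k-1}k\,\theta\Bigr).$$
The hypothesis $\theta<\theta_k(q)$ says exactly that
$$(2k+2)^8<q^{\kappa/2}.\tag{4.1}$$

Since $\alpha$ is irrational, its continued fraction supplies fractions $a/Q$ as in Corollary 1.4.1 with $w=\deg Q$ arbitrarily large. For each of them take
$$n=\Bigl\lfloor\frac{2w}{k+\theta}\Bigr\rfloor,\qquad m=\lceil\theta n\rceil.$$
Then both $n-w/k$ and $(w-m)/k$ equal $d-\kappa n+O(1)$. By Corollary 1.4.1, for large $w$ we may take $s=d-\kappa n+O(1)$ in Theorem 4.1.1. This gives
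$$\Psi=q^d\Bigl(1+O_{q,k,\theta}\bigl((2k+2)^{8n}q^{-\kappa n/2}\bigr)\Bigr).$$
By (4.1), we have $\Psi\sim q^d$.

**4.2.2.** Proper prime powers contribute $o(q^d)$. This follows from the first bound of Lemma 4.1.2 if $\theta<1/2$. If $\theta>1/2$, it follows from the second bound and (4.1).

Along our sequence of degrees $n$, the number of primes $P$ of degree $n$ with $\|f(P)\|<q^{-m}$ is therefore asymptotic to $q^{n-m}/n$. Since $q^{-m}\le|P|^{-\theta}$, the theorem follows. ∎

### 4.3. Proof of Theorem C

**4.3.1.** Take $f(X)=\alpha X^k$ and $m=\lceil\theta n\rceil$. Suppose that no non-zero $x\in\mathbb F_q[t]$ of degree at most $n$ satisfies $\|\alpha x^k\|<q^{-m}$. We claim that $2E_\nu>N=k\nu+m$ whenever $S_\nu$ is non-empty.

Otherwise some $r=r(x)$, with $x\in S_\nu$, has a denominator of degree at most $N/2$. Since $\alpha$ has coefficients in $\mathbb F_q$, every Galois conjugate of $r$ also satisfies (1.1). By $(*)$, each conjugate equals $r$, so $r\in\mathbb F_q(t)$.

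Let $y$ be the monic polynomial of least degree for which $ry^k$ is a polynomial. Then $y\in\mathbb F_q[t]$, and $y$ divides $x$. By (1.1), $\|\alpha y^k\|<q^{-m}$. This contradicts our supposition and proves the claim.

**4.3.2.** Proposition 1.3.1 and (1.3) now give
$$\dim\operatorname{Crit}\le\frac n2-\frac m{2k}+2=d-\kappa n+O(1),$$
with $\kappa$ as in 4.2.1 and a constant independent of $\alpha$. By Theorem 4.1.1 and (4.1), we have $\Psi>0$ once $n\ge n_0(q,k,\theta)$. This again contradicts our supposition. ∎
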